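\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb, mathtools}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Einstein fillings under Weyl pinching]{Conformally Compact Einstein Fillings under Weyl Pinching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an existence theorem for conformally compact Einstein metrics in boundary dimension $n\ge 200$ which requires neither symmetry nor closeness to a known solution. A hyperbolic filling can be continued along every path of conformal classes satisfying $\|W\|_{L^{n/2}}<Y/(9n)$, where $W$ is the Weyl tensor and $Y$ is the Yamabe constant. As $n\to\infty$, our best constant is asymptotic to the threshold in the Bochner rigidity argument for positive Einstein manifolds. We deduce that every metric on $S^n$ whose curvature operator lies between $1$ and $61/60$ is the conformal infinity of an Einstein metric on the ball.
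\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and setup}
Let $X^{n+1}$ be a compact connected manifold with connected boundary $M$. A complete metric $g_+$ on the interior $\mathring X$ is \emph{conformally compact Einstein} (CCE) if $Ric_{g_+}=-ng_+$ and, for a defining function $\rho$, the metric $\rho^2g_+$ has a $C^2$ extension to $X$. We assume that this extension induces a smooth metric $h$ on $M$. The class $[h]$ is the \emph{conformal infinity} of $g_+$, and $g_+$ is a \emph{filling} of $[h]$. The basic problem is to decide which conformal classes have a filling.

Graham and Lee \cite{GL} filled all classes sufficiently close to the round sphere. Their theorem extends to neighborhoods of nondegenerate fillings \cite{Bi, L2} and to boundary connected sums \cite{MP}. To go further by a continuity or degree argument \cite{A}, one has to bound the curvature of the filling in terms of its conformal infinity. This is the aim of the compactness theorems in \cite{CG, CGJQ}, and of the Liouville-type theorems of S.~Lee \cite{SL} and Lee and Wang \cite{LW}, which concern the limits of a boundary blow-up.

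For $n=3$, Chang and Ge \cite{CG} obtained fillings in a neighborhood of definite size of the round class. The program has since been completed for all classes of positive Yamabe type on $S^3$; see Loren \cite{Lo} and Mazurowski, Wang, Yao and Zhou \cite{MWYZ}. The exclusion of interior blow-up in these works uses four-dimensional topology.

In higher dimensions positive scalar curvature is not enough. Gursky and Han \cite{GH} found classes of positive Yamabe type on $S^7$ with no filling on the ball, and B\"ohm's examples \cite{Bo} have positive conformal infinities and arbitrarily large curvature. To our knowledge, the existence theorems in the literature for $n\ge4$ rely on symmetry, perturbation or gluing.

Our starting point is \cite[Theorem 1.1]{SL}, which, following \cite{L1, Q, CC}, carries the positivity of scalar curvature from the boundary into the filling by means of an adapted metric and the maximum principle. We show that in high dimensions a bound on the Weyl curvature can be carried in the same way, and that this is enough for existence.

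\subsection{Main results}
Throughout, $n\ge200$. The first result is a sphere theorem for the filling problem, with a pinching constant independent of the dimension. The curvature operator $\cR$ is normalized to be the identity on the unit sphere.

\begin{theorem}\label{thm:sphere}
Let $(M^n,h)$ be closed and simply connected, with $1\le\cR_h\le\frac{61}{60}$. Then $(M,[h])$ is the conformal infinity of a CCE manifold diffeomorphic to the ball.
\end{theorem}

It is deduced from a general theorem whose hypothesis involves only the conformal class. We write $|W|^2=\sum W_{ijkl}^2$, and $Y(M,[h])$ for the infimum of the total scalar curvature over metrics of unit volume in $[h]$. In (\ref{eq:constants}) below we define explicit constants
$$c_n>\tfrac19,\qquad B_n\asymp n^{3/2}.$$

\begin{definition}\label{def:pinched}
Let $0<\tau\le1$. A conformal class on $M$ is \emph{$\tau$-pinched} if it contains a metric $h$ satisfying one of the inequalities
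\begin{equation}\label{eq:pinched}
\max_M|W_h|<\tau\,\frac{c_n}{n}\,\min_MR_h,\qquad\quad \|W_h\|_{L^{n/2}}<\tau\,\frac{c_n}{n}\,Y(M,[h]).
\end{equation}
It is \emph{Weyl pinched} if it is $1$-pinched.
\end{definition}

\begin{theorem}\label{thm:exist}
Let $[h_s]$, $0\le s\le1$, be a smooth path of Weyl pinched classes on $M=\partial X$. Suppose that $[h_0]$ has a filling on $X$ with $\sup|W|\le B_n$, for instance a hyperbolic one. Then every $[h_s]$ has a filling on $X$ with $\sup|W|\le B_n$, and these fillings are nondegenerate.

In particular, the whole component of the round class in the set of Weyl pinched classes on $S^n$ can be filled on the ball.
\end{theorem}

Nondegenerate means that the gauged linearized Einstein operator has no $L^2$ kernel. Nothing is assumed about the traceless Ricci tensor or the derivatives of curvature. The component of the round class contains classes of arbitrarily small Yamabe constant (Remark \ref{rem:collapse}).

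The size of $c_n$ has a geometric meaning. The Bochner formula shows that a closed Einstein $n$-manifold with $q|W|<2R/n$ has constant curvature, where $q$ is the norm of the quadratic term in the curvature equation; compare \cite{Si, HV}. We have $c_n=(2-o(1))/q$. Thus, as $n\to\infty$, Theorem \ref{thm:exist} reaches this threshold for boundaries that need not be Einstein. See also Remark \ref{rem:sharp}.

The main step is the following gap estimate.

\begin{theorem}\label{thm:gap}
Let $(X^{n+1},g_+)$ be a CCE manifold with $\tau$-pinched conformal infinity. If $\sup|W_{g_+}|\le B_n$, then
$$\sup|W_{g_+}|\le\tau\sqrt{1-12/n}\;B_n .$$
\end{theorem}

The maximum principle for $|W|$ has been used on CCE manifolds before, for example by Shi and Tian \cite{ST}. It needs $W$ to decay faster than $\rho^2$, which forces the boundary to be conformally flat. Indeed, the linear part of the equation for $W$ is $\Delta+2n$, while $(\Delta+2n)\rho^2\approx4\rho^2$ has the wrong sign. We use the second Bianchi identity to move this error onto the normal components of $W$. We then absorb it by giving those components a slightly smaller weight in the norm.

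We do not treat $4\le n<200$, and we have not optimized the numbers $200$ and $61/60$. We also leave open whether the Weyl pinched classes on $S^n$ form a connected set modulo diffeomorphisms.

\subsection{Organization of the paper}
Section 2 fixes the constants and recalls the adapted metric. Section 3 contains the Bochner inequality for the modified norm. Theorem \ref{thm:gap} is proved in Section 4. In Section 5 we prove Theorem \ref{thm:exist} by solving an ordinary differential equation in a Banach space. In Section 6 we prove Theorem \ref{thm:sphere}, using the level sets of an expanding Ricci soliton as the path.

\section{Preliminaries}

\subsection{Curvature tensors and constants}
Repeated indices are summed in an orthonormal frame, and the squared norm of a tensor is the sum of the squares of its components. Sectional curvatures are $R_{1212}$, and $\Delta=-\nabla^*\nabla$. For an algebraic curvature tensor $S$ put
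$$Q(S)_{ijkl}=S_{ijpq}S_{klpq}+2S_{ipkq}S_{jplq}-2S_{iplq}S_{jpkq},\qquad (\hat Se)_{ik}=S_{ipkq}e_{pq}.$$
The map $Q$ preserves Weyl tensors, and the associated trilinear form is symmetric \cite{BW}. Let $q$ be the maximum of $|Q(W)|$ over Weyl tensors of norm one on $\R^{n+1}$.

\begin{lemma}\label{lemma:q}
For symmetric $e$ we have $|\la\hat We,e\ra|\le|W||e|^2/\sqrt2$. Moreover, $1\le q\le2+\sqrt2$.
\end{lemma}

\begin{proof}
We have $2\la\hat We,e\ra=W_{ipkq}(e_{ik}e_{pq}-e_{iq}e_{pk})$, and the tensor in parentheses has norm at most $\sqrt2|e|^2$.

The norm of a symmetric trilinear form on a Euclidean space is attained on the diagonal \cite{Ba}, so $q=\max_{|W|=1}\la Q(W),W\ra$. Let $\lambda_i$ and $\mu_j$ be the eigenvalues of $\hat W$ on skew and on symmetric tensors. For skew $e$, the first Bianchi identity gives $(\hat We)_{ik}=\frac12W_{ikpq}e_{pq}$. Hence $\sum\lambda_i^2=\frac14$, $\sum\mu_j^2=\frac34$, and $\mu_j^2\le\frac12$. It follows that
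$$\la Q(W),W\ra=12\sum\lambda_i^3+4\sum\mu_j^3\le\tfrac{12}{8}+4\big(2^{-3/2}+4^{-3/2}\big)=2+\sqrt2 .$$

Finally let $m\in\{n,n+1\}$ be even. The Einstein product $S^{m/2}\times S^{m/2}$ satisfies $Q(W)=\frac{2R}{m}W$ and $|W|^2=\frac{2R^2}{(m-1)(m-2)}$. Therefore $q\ge\sqrt{2(m-1)(m-2)}/m\geq1$.
\end{proof}

We fix the following numbers:
\begin{equation}\label{eq:constants}
\begin{gathered}
\alpha=\frac6n,\qquad A=\frac{\sqrt n}{25},\qquad \theta=\frac1{4+6A},\qquad \eta=\theta^\theta(1-\theta)^{1-\theta},\\
\Lambda=\frac2q(1-2\alpha)(n-4-12A),\qquad t_*=(1-2\alpha)\frac A{1+A},\\
B_n=\Lambda A,\qquad c_n=\frac{\eta\,t_*\Lambda}{n-1}.
\end{gathered}
\end{equation}
For $n\ge200$ one has $\theta\ge27/n$. Also
$$\frac{qc_n}2=\eta\cdot(1-2\alpha)^2\cdot\frac A{1+A}\cdot\frac{n-4-12A}{n-1}.$$
Each factor increases to $1$ with $n$, and the product exceeds $\frac15$ at $n=200$. Thus $c_n>\frac19$ and $qc_n\to2$.

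\subsection{CCE manifolds and the adapted metric}
Write $\cE(g)=Ric_g+ng$ and $\delta=n/2$. A metric $h$ on $M$ determines the truncated Fefferman--Graham metric
$$g_h=y^{-2}(dy^2+h_y),\qquad h_y=h-y^2\mathsf P_h+\cdots,$$
on a collar $M\times(0,y_0]$. Here $\mathsf P_h$ is the Schouten tensor, and $h_y$ is a polynomial in $y$ of degree less than $n$ which depends smoothly on $h$. It satisfies $|\cE(g_h)|_{g_h}=O(y^{n-1})$, with all derivatives \cite{FG}.

For $z$ in the collar, let $D_z$ be the coordinate cube with center $z$ and side $y(z)$, rescaled to unit size. Let $|e|_{j;z}$ be the $C^{j,1/2}$ norm of a tensor $e$ in these rescaled coordinates. We denote by $C^j_\delta$ the Banach space of locally $C^{j,1/2}$ tensors on $\mathring X$ with $\sup_zy(z)^{-\delta}|e|_{j;z}<\infty$.

By the regularity theorem of \cite{CDLS}, for every filling $g_+$ and every representative $h$ of its conformal infinity there is a collar in which $g_+-g_h\in C^4_\delta$. Conversely, an Einstein metric of this form has a $C^4$ compactification and is smooth in harmonic coordinates, so it is isometric to a filling of $[h]$.

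At $y=0$ the curvature tensor of $y^2g_+$ is the sum of $W_h$ and the Kulkarni--Nomizu product of $\mathsf P_h$ with $y^2g_+$. Consequently $W=W_{g_+}$ satisfies
\begin{equation}\label{eq:Wboundary}
y^{-2}|W|\longrightarrow|W_h|_h\quad\text{uniformly as }y\to0 .
\end{equation}
Since $g_+$ is Einstein, $W$ satisfies the second Bianchi identity, and
\begin{equation}\label{eq:W}
\nabla_iW_{ijkl}=0,\qquad \Delta W+2nW+Q(W)=0 .
\end{equation}

By \cite{L1, Q}, there is a unique positive solution of $\Delta v=(n+1)v$ with
$$v=\frac1y+\frac{R_h}{4n(n-1)}\,y+O(y^2),$$
and the expansion may be differentiated. The metric $v^{-2}g_+$ is the adapted metric with parameter $n+1$ of \cite{CC, SL}. Put
$$a=d\log v,\qquad f=1-|a|^2,\qquad F=v^2f,\qquad T=v^{-1}\nabla^2v-g_+ .$$
The tensor $T$ is trace-free. Differentiation and the Bochner formula give
\begin{equation}\label{eq:a}
\begin{gathered}
\nabla a=g_+-a\otimes a+T,\qquad \Delta\log v=n+f,\\
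\Delta a=-(n+2f)a-2T(a),\qquad \Delta F=-2v^2|T|^2 .
\end{gathered}
\end{equation}
The function $F$ has boundary value $R_h/(n(n-1))$. If $R_h>0$, the maximum principle therefore gives Lee's estimate
\begin{equation}\label{eq:Lee}
v^2\ge F\ge\frac{\min R_h}{n(n-1)},\qquad |a|<1 .
\end{equation}

\section{A Bochner inequality for the Weyl curvature}

In this section $g_+$ is a filling of $[h]$, with $R_h>0$. Let $\iota_a$ denote contraction with $a$ in the first slot, and put $\beta=\iota_aW$. Since $W$ is skew in its first two indices,
\begin{equation}\label{eq:half}
|\iota_eW|^2\le\tfrac12|W|^2\quad\text{whenever }|e|\le1 .
\end{equation}
For a covariant tensor $B$ define
$$(\cD B)_{m\,i_1\dots i_k}=\sum_{j=1}^ka_{i_j}B_{i_1\dots i_{j-1}m\,i_{j+1}\dots i_k}.$$
We set
\begin{gather*}
K=2a\otimes W+\cD W,\qquad Z=\nabla W+K,\\
Z'_{mjkl}=a_iZ_{mijkl}-(\cD\beta)_{mjkl}+(T+fg_+)_{mi}W_{ijkl}.
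\end{gather*}

\begin{lemma}\label{lemma:identities}
We have $|K|^2=8|a|^2|W|^2+16|\beta|^2$, and
\begin{align}
\tfrac12v^{-4}\Delta(v^4|W|^2)&=|Z|^2-16|\beta|^2+2f|W|^2-\la Q(W),W\ra,\label{eq:id1}\\
\tfrac12v^{-4}\Delta(v^4|\beta|^2)&=|Z'|^2-(n+1-3f)|\beta|^2\label{eq:id2}\\
&\qquad+2T_{mi}\nabla_mW_{ijkl}\,\beta_{jkl}-\la\iota_aQ(W),\beta\ra.\notag
\end{align}
\end{lemma}

\begin{proof}
By (\ref{eq:a}), every tensor $B$ satisfies
\begin{equation}\label{eq:general}
\tfrac12v^{-4}\Delta(v^4|B|^2)=|\nabla B|^2+\la\Delta B+8\nabla_aB,B\ra+(2n+2f+8|a|^2)|B|^2 .
\end{equation}

The symmetries of $W$ give $\la a\otimes W,\cD W\ra=4|\beta|^2$ and
$$|\cD W|^2=4|a|^2|W|^2+4a_iW_{mjkl}\,(a_jW_{imkl}+a_kW_{ijml}+a_lW_{ijkm}).$$
By the first Bianchi identity the three cross terms equal $-|\beta|^2$, $\frac12|\beta|^2$ and $\frac12|\beta|^2$. They cancel, and the formula for $|K|^2$ follows.

Contracting the second Bianchi identity with $a_iW_{mjkl}$ gives
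$$a_iW_{mjkl}\nabla_mW_{ijkl}=\tfrac12\la\nabla_aW,W\ra .$$
Hence $\la\nabla W,K\ra=4\la\nabla_aW,W\ra$, and
$$|Z|^2=|\nabla W|^2+8\la\nabla_aW,W\ra+8|a|^2|W|^2+16|\beta|^2 .$$
Together with (\ref{eq:W}) and (\ref{eq:general}), this proves (\ref{eq:id1}).

Next, we have
\begin{align*}
\nabla_m\beta_{jkl}&=a_i\nabla_mW_{ijkl}+W_{mjkl}-a_m\beta_{jkl}+T_{mi}W_{ijkl},\\
a_iZ_{mijkl}&=a_i\nabla_mW_{ijkl}+2a_m\beta_{jkl}+|a|^2W_{mjkl}+(\cD\beta)_{mjkl}.
\end{align*}
Therefore $Z'=\nabla\beta+3a\otimes\beta$ and $\nabla_a\beta=\iota_a\nabla_aW+f\beta+\iota_{T(a)}W$. Write $T\cdot\nabla W$ for $T_{mi}\nabla_mW_{ijkl}$. By (\ref{eq:W}) and (\ref{eq:a}),
\begin{align*}
\Delta\beta&=\iota_a\Delta W-2\iota_a\nabla_aW+2T\cdot\nabla W-(n+2f)\beta-2\iota_{T(a)}W\\
&=-3n\beta-2\nabla_a\beta+2T\cdot\nabla W-\iota_aQ(W).
\end{align*}
Substituting this into (\ref{eq:general}) and completing the square gives (\ref{eq:id2}).
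\end{proof}

The only negative quadratic term in (\ref{eq:id1}) is $-16|\beta|^2$, while $|\beta|^2$ appears in (\ref{eq:id2}) with a coefficient close to $-n$. This suggests the modified norm
$$N^2=|W|^2-4\alpha|\beta|^2,\qquad (1-2\alpha)|W|^2\le N^2\le|W|^2 .$$

\begin{proposition}\label{prop:bochner}
Where $W\ne0$, the function $u=v^4N^2$ satisfies
$$\frac{\Delta u}{2u}\ge-\frac{54}n|T|^2-\frac{qN}{1-2\alpha}.$$
\end{proposition}

\begin{proof}
As in (\ref{eq:half}), the first term of $Z'$ has squared norm at most $\frac12|Z|^2$. Since $a_j\beta_{jkl}=0$, we have $|\cD\beta|^2=3|a|^2|\beta|^2-2|a_k\beta_{jkl}|^2\le3|\beta|^2$. Diagonalizing $T$ and using (\ref{eq:half}), we see that the last term of $Z'$ has norm at most $(f+|T|/\sqrt2)|W|$. The inequality $(x_1+x_2+x_3)^2\le4x_1^2+4x_2^2+2x_3^2$ now gives
$$|Z'|^2\le2|Z|^2+12|\beta|^2+\big(6f+\tfrac32|T|^2\big)|W|^2 .$$
Since $|\nabla W|\le|Z|+|K|\le|Z|+4|W|$, we also have
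$$8\alpha|T||\nabla W||\beta|\le\tfrac12|Z|^2+4|\beta|^2+80\alpha^2|T|^2|W|^2 .$$
The Cauchy--Schwarz inequality for the inner product defining $N$ gives
$$\la Q(W),W\ra-4\alpha\la\iota_aQ(W),\beta\ra\le|Q(W)|\,N\le\frac{qN^3}{1-2\alpha}.$$
Subtracting $4\alpha$ times (\ref{eq:id2}) from (\ref{eq:id1}), we obtain
\begin{align*}
\tfrac12v^{-4}\Delta u\ge{}&\big(\tfrac12-8\alpha\big)|Z|^2+\big(4\alpha(n-14)-20\big)|\beta|^2+(2-24\alpha)f|W|^2\\
&-(6\alpha+80\alpha^2)|T|^2|W|^2-\frac{qN^3}{1-2\alpha}.
\end{align*}
For $\alpha=6/n\le0.03$ the three coefficients in the first line are positive, and $(6\alpha+80\alpha^2)/(1-2\alpha)\le9\alpha=54/n$.
\end{proof}

\section{Conformal infinity with pinched Weyl curvature}

\subsection{Choice of the representative}
Both inequalities in (\ref{eq:pinched}) lead to the same pointwise condition.

\begin{lemma}\label{lemma:rep}
A $\tau$-pinched class contains a metric $h$ such that, with $t=\tau t_*$,
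\begin{equation}\label{eq:rep}
R_h\ge n(n-1),\qquad |W_h|\le t\Lambda\Big(\frac{R_h}{n(n-1)}\Big)^\theta .
\end{equation}
\end{lemma}

\begin{proof}
Under the first inequality in (\ref{eq:pinched}), scale $h$ so that $\min R_h=n(n-1)$, and use $\eta\le1$.

Assume the second inequality. Put
$$p=\frac{n+2}{n-2},\qquad Y_0=\frac{Y(M,[h])}{n(n-1)},\qquad \mathsf L=\frac1{n(n-1)}\Big(-\frac{4(n-1)}{n-2}\Delta_h+R_h\Big).$$
Since $Y_0>0$, the operator $\mathsf L^{-1}$ preserves positivity, and it maps $L^{(p+1)/p}$ to $L^{p+1}$ with norm at most $1/Y_0$. By hypothesis there is a smooth function $w>|W_h|/(t\Lambda)$ with $\|w\|_{L^{n/2}}\le\eta Y_0$. We solve
\begin{equation}\label{eq:semilinear}
\mathsf L\varphi=G(\varphi)\coloneqq\varphi^p+w^{1/\theta}\varphi^{e},\qquad e=p-\frac{p-1}\theta\in(0,1).
\end{equation}

Define $b>0$ by $b^{p-1}=(1-\theta)Y_0$. If $\varphi\ge0$ and $\|\varphi\|_{L^{p+1}}\le b$, then H\"older's inequality gives
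$$\|G(\varphi)\|_{L^{(p+1)/p}}\le b^p+(\eta Y_0)^{1/\theta}b^e=b^p\Big(1+\frac\theta{1-\theta}\Big)=Y_0b .$$
So $\mathsf L^{-1}G$ preserves this set of functions. It is also monotone. As $e<1$, a small positive constant is a subsolution of (\ref{eq:semilinear}). Its iterates increase, stay bounded in $H^1$, and converge to a positive weak solution $\varphi$. This solution is smooth by \cite{BK} and elliptic regularity.

The metric $\tilde h=\varphi^{p-1}h$ satisfies
$$\frac{R_{\tilde h}}{n(n-1)}=1+(w\varphi^{1-p})^{1/\theta},\qquad |W_{\tilde h}|_{\tilde h}\le t\Lambda\,w\varphi^{1-p},$$
which implies (\ref{eq:rep}).
\end{proof}

\subsection{Proof of Theorem \ref{thm:gap}}
Choose $h$ as in Lemma \ref{lemma:rep}, and put $\sigma=F^\theta v^{-2}$. By (\ref{eq:Lee}), $v^2\ge F\ge1$, so $0<\sigma\le1$. The superharmonicity of $F$ will absorb the term $|T|^2$ in Proposition \ref{prop:bochner}.

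\begin{lemma}\label{lemma:barrier}
For $t'>0$ let $\Phi=t'\sigma/(1-t'\sigma)$ and $\Xi=v^4\Phi^2$. Wherever $0<\Phi\le A$,
$$\frac{\Delta\Xi}{2\Xi}<-2\theta|T|^2-2(n-4-12A)\Phi .$$
\end{lemma}

\begin{proof}
Let $\xi=d\log F$. By (\ref{eq:a}),
$$d\log\sigma=\theta\xi-2a,\qquad \Delta\log\sigma=-\theta\big(2|T|^2/f+|\xi|^2\big)-2(n+f).$$
Since $d\log\Phi=(1+\Phi)\,d\log\sigma$, we get
\begin{align*}
\frac{\Delta\Xi}{2\Xi}&=\Delta\log(v^2\Phi)+2|d\log(v^2\Phi)|^2\\
&=-(1+\Phi)\theta\big(2|T|^2/f+|\xi|^2\big)-2(n+f)\Phi\\
&\qquad+\Phi(1+\Phi)|\theta\xi-2a|^2+2|(1+\Phi)\theta\xi-2\Phi a|^2\\
&<-2\theta|T|^2-2(n-4-12\Phi)\Phi-(1+\Phi)\theta\big(1-\theta(4+6\Phi)\big)|\xi|^2 .
\end{align*}
In the last step we used $0<f\le1$ and $|a|<1$. Finally, $\theta(4+6\Phi)\le1$ when $\Phi\le A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let
$$t'=\sup_{\mathring X}\frac N{(\Lambda+N)\sigma}.$$
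By (\ref{eq:Wboundary}) and (\ref{eq:rep}), the upper limit of this quotient at $M$ is at most $t$. Suppose that $t'>t$. Then the supremum is attained at an interior point $z$, where $t'\sigma<1$. Near $z$ we have $N\le\Lambda\Phi$, with equality at $z$. Since $N\le B_n=\Lambda A$, it follows that $0<\Phi(z)\le A$.

The quotient $u/\Xi$ has a local maximum at $z$, so $\Delta u/u\le\Delta\Xi/\Xi$ there. Proposition \ref{prop:bochner} and Lemma \ref{lemma:barrier} give
$$-\frac{54}n|T|^2-\frac{q\Lambda\Phi}{1-2\alpha}<-2\theta|T|^2-2(n-4-12A)\Phi .$$
The terms containing $\Phi$ are equal by the definition of $\Lambda$, and $2\theta\ge54/n$. This is a contradiction.

Thus $t'\le t$, and
$$N\le\frac{\Lambda t\sigma}{1-t\sigma}\le\frac{\tau\Lambda t_*}{1-t_*}\le\tau(1-2\alpha)\Lambda A .$$
The theorem follows from $|W|\le N/\sqrt{1-2\alpha}$.
\end{proof}

\begin{remark}\label{rem:sharp}
Lemma \ref{lemma:q} and its proof give $2-\sqrt2-o(1)\le c_n\le\sqrt2+o(1)$. For even $n$, every product of two round spheres of dimension $n/2$, of any radii, has
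$$\frac{n|W|}R=\frac{\sqrt2\,n}{\sqrt{(n-1)(n-2)}}=\sqrt2+o(1).$$
B\"ohm's family of fillings of such products \cite{Bo} has unbounded curvature. So one should not expect the estimate to persist beyond this value. We do not claim that $c_n$ is optimal.
\end{remark}

\section{Continuation of fillings}

\subsection{The linearized equation}
Let $\mathsf B_gk=-\operatorname{div}k+\frac12d\operatorname{tr}k$ be the Bianchi operator, and let $\mathsf D_g\omega$ be the symmetric part of $\nabla\omega$. Put
$$P_g=\Delta_L+2n,\qquad P'_g=\nabla^*\nabla-Ric_g,$$
where $\Delta_L=\nabla^*\nabla+\cdots$ is the Lichnerowicz Laplacian on symmetric $2$-tensors, and $P'_g$ acts on $1$-forms. For every metric $g$ one has \cite{Be}
\begin{equation}\label{eq:linear}
D\cE_g(k)=\tfrac12P_gk-\mathsf D_g\mathsf B_gk,\qquad 2\,\mathsf B_g\mathsf D_g=P'_g,\qquad \mathsf B_g\cE(g)=0 .
\end{equation}
The next lemma uses the barrier method of \cite{GL}, with a power of $v$ as the barrier.

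\begin{lemma}\label{lemma:invert}
Let $g$ be a filling of $[h]$, with $R_h>0$ and $\sup|W|\le B_n$. Then $g$ is nondegenerate, the operators $P_g,P'_g\colon C^4_\delta\to C^2_\delta$ and $P'_g\colon C^3_\delta\to C^1_\delta$ are isomorphisms, and
$$\sup v^\delta|k|\le\sup v^\delta|P_gk|\qquad\text{for all }k\in C^4_\delta .$$
\end{lemma}

\begin{proof}
Here $P_gk=-\Delta k-2\hat Wk-2k+2(\operatorname{tr}k)g$. By Lemma \ref{lemma:q},
$$\Delta|k|\ge-(2+\sqrt2B_n)|k|-|P_gk|$$
where $k\ne0$. By (\ref{eq:a}), $\Delta v^{-j}\le-j(n-j)v^{-j}$ for $j>0$. Since $B_n\le2n^{3/2}/25$, we have $j(n-j)>3+\sqrt2B_n$ for $j=\delta-1$ and $j=\delta$. Hence $|k|\le|P_gk|$ at any interior maximum of $v^j|k|$.

The case $j=\delta-1$ proves injectivity on $C^4_\delta$. The case $j=\delta$ shows that the Dirichlet problems on an exhaustion of $\mathring X$ are uniquely solvable, with the stated bound. Passing to the limit by the Schauder estimates gives surjectivity and the estimate. The argument for $P'_g=-\Delta+n$ is the same.

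The positive supersolution $v^{-\delta}$ shows that $-\Delta\ge n^2/4$ on $L^2$. Hence $P_g$ is positive on $L^2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:exist}}
All the classes $[h_s]$ have positive Yamabe constant. Using the first eigenfunction of the conformal Laplacian, choose representatives $h_s$ with $R_{h_s}>0$, depending smoothly on $s$. Let $g_0$ be the given filling, and fix a collar in which $g_0-g_{h_0}\in C^4_\delta$.

\medskip
\noindent\emph{Step 1: the differential equation.}
Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For a small $r_0$ and a large $L$, to be chosen in Step 2, put
$$r(s)=r_0e^{-Ls},\qquad \psi_s=\chi\big(y/r(s)\big)\,\partial_sg_{h_s}.$$
We look for metrics $g_s=g_0+\int_0^s\psi_{s'}\,ds'+b_s$, with $b_s\in C^4_\delta$, solving
\begin{equation}\label{eq:ode}
\partial_sb_s=k_s\coloneqq-2P_{g_s}^{-1}D\cE_{g_s}(\psi_s),\qquad b_0=0 .
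\end{equation}
Near $M$ we have $g_s-g_{h_s}\in C^4_\delta$ and $D\cE_{g_{h_s}}(\psi_s)=\partial_s\cE(g_{h_s})=O(y^{n-1})$. Therefore $D\cE_{g_s}(\psi_s)\in C^2_\delta$.

Let $\cU\subset[0,1]\times C^4_\delta$ be the relatively open set on which the corresponding tensor $g$ is positive definite and the maps $P_g\colon C^4_\delta\to C^2_\delta$ and $P'_g\colon C^3_\delta\to C^1_\delta$ are invertible. On $\cU$ the right side of (\ref{eq:ode}) is continuous, and locally Lipschitz in $b$. By Lemma \ref{lemma:invert}, $(0,0)\in\cU$. Let $I$ be the maximal interval of existence in $\cU$.

The metrics $g_s$ are Einstein. Indeed, (\ref{eq:linear}) gives $\partial_s\cE(g_s)=-\mathsf D_{g_s}\omega_s$, where $\omega_s=\mathsf B_{g_s}k_s$. Differentiating $\mathsf B_{g_s}\cE(g_s)=0$ gives
$$P'_{g_s}\omega_s=2(\partial_s\mathsf B_{g_s})\,\cE(g_s).$$
Thus $\|\partial_s\cE(g_s)\|_{C^2_\delta}\le C\|\cE(g_s)\|_{C^2_\delta}$ on compact subintervals of $I$, and $\cE(g_s)=0$ by Gronwall's inequality.

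The function $s\mapsto\sup|W_{g_s}|$ is continuous and starts in $[0,B_n]$. By Theorem \ref{thm:gap} it never equals $B_n$. Hence
\begin{equation}\label{eq:Wbound}
\sup|W_{g_s}|\le B_n\qquad\text{for all }s\in I .
\end{equation}

\medskip
\noindent\emph{Step 2: control of a collar.}
Let $U_s=\{y\le4r(s)\}$, and define
$$\|e\|_s=\sup_{z\in U_s}\big(r(s)/y(z)\big)^\delta|e|_{4;z},$$
where the local norm is taken over $D_z\cap U_s$. Note that
\begin{equation}\label{eq:monotone}
\|e\|_s\le e^{-\delta L(s-s')}\|e\|_{s'}\qquad\text{for }s'\le s .
\end{equation}
Fix a small $\epsilon>0$. In this step $\epsilon$ and $C$ depend only on $n$ and the path $h_s$; in particular they do not depend on $L$ or on the small number $r_0$. We claim that
\begin{equation}\label{eq:claim}
\|g_s-g_{h_s}\|_s\le\epsilon\quad\Longrightarrow\quad\|k_s\|_s\le C .
\end{equation}

Write $r=r(s)$, and let $v$ be the eigenfunction of $(g_s,h_s)$. We first show that $C^{-1}\le yv\le C$ on $U_s$. By (\ref{eq:Lee}),
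\begin{equation}\label{eq:radial}
|y\partial_y\log v|\le|y\partial_y|_{g_s}\le1+C\epsilon(y/r)^\delta\le\tfrac32 .
\end{equation}
Integrating from $y=0$, where $yv=1$, gives the lower bound.

For the upper bound put $\bar v=y^{-1}+r^{-1}+y^2r^{-3}$. On $U_s$ we have
$$\Delta y^j=\big(j(j-n)+O(y^2+\epsilon(y/r)^\delta)\big)y^j,$$
so $\Delta\bar v<(n+1)\bar v$ if $\epsilon$ and $r_0$ are small. Thus $v/\bar v$ has no interior maximum in $U_s$. It has no maximum on $\{y=4r\}$ either, because there $y\partial_y\log\bar v=\frac{127}{69}$, which exceeds the bound in (\ref{eq:radial}). Since $v/\bar v\to1$ at $M$, we conclude that $v\le\bar v\le C/y$.

The tensor $D\cE_{g_s}(\psi_s)$ is supported in $\{y\le r\}$, and its local $C^{2,1/2}$ norm is at most $C(y/r)^\delta$. For $y\ge r/4$ this is immediate, and for $y\le r/4$ it follows by comparison with $\partial_s\cE(g_{h_s})$. On $U_s$, the weight $(y/r)^\delta$ is comparable to $(rv)^{-\delta}$. Lemma \ref{lemma:invert} therefore gives $|k_s|\le C(rv)^{-\delta}$ on all of $\mathring X$.

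By (\ref{eq:Wbound}) and the Einstein equation, the curvature of $g_s$ and all its covariant derivatives are uniformly bounded. So the interior Schauder estimates, in H\"older norms defined by the Levi-Civita connection of $g_s$, hold with uniform constants. No injectivity radius bound is needed, since one can pull back by the exponential map. As $|d\log v|<1$, we obtain
\begin{equation}\label{eq:intrinsic}
\|k_s\|_{C^{4,1/2}(B_{g_s}(z,1),\,g_s)}\le C\big(rv(z)\big)^{-\delta}\qquad\text{for all }z\in\mathring X .
\end{equation}
On $D_z\cap U_s$ the coefficients of $g_s$ are controlled in $C^{4,1/2}$ by assumption, so (\ref{eq:intrinsic}) also bounds the coordinate norm. This proves (\ref{eq:claim}).

Suppose now that $\|g_{s'}-g_{h_{s'}}\|_{s'}\le\epsilon$ for all $s'<s$. We have
$$g_s-g_{h_s}=(g_0-g_{h_0})+\int_0^sk_{s'}\,ds'+\int_0^s\big(\chi(y/r(s'))-1\big)\,\partial_{s'}g_{h_{s'}}\,ds' .$$
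The last integrand has $\|\cdot\|_s$-norm at most $C$, and it vanishes on $U_s$ unless $s-s'\le(\log8)/L$. By (\ref{eq:monotone}) and (\ref{eq:claim}),
$$\|g_s-g_{h_s}\|_s\le C(g_0)\,r_0^\delta+C/L .$$
Choose $L$ and $r_0$ so that the right side is at most $\epsilon/2$. By (\ref{eq:monotone}) and continuity, the bound $\epsilon$ then persists slightly beyond $s$. Hence it holds on all of $I$, and so does (\ref{eq:intrinsic}).

\medskip
\noindent\emph{Step 3: conclusion.}
We have $r(s)\ge r(1)>0$, and $v$ has a uniform positive lower bound by (\ref{eq:Lee}). Thus $\partial_sg_s=\psi_s+k_s$ is uniformly bounded in the $C^{4,1/2}$ norm of $g_s$. In particular the metrics $g_s$ are uniformly equivalent.

Cover the compact set $\mathring X\setminus\{y<r(1)\}$ by fixed charts. For $1\le j\le4$, the coordinate derivative $\partial^j\partial_sg_s$ differs from $\nabla^j\partial_sg_s$ by a term linear in $\partial^jg_s$ and terms of lower order. Gronwall's inequality, applied for each $j$ in turn and then to the H\"older seminorm, bounds $g_s$ and $k_s$ in $C^{4,1/2}$ on this set. Together with Step 2, this shows that $k_s$ is bounded in $C^4_\delta$.

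Consequently $b_s$ converges in $C^4_\delta$ as $s\to\sup I$. The limit metric is a filling which satisfies (\ref{eq:Wbound}). By Lemma \ref{lemma:invert} it corresponds to a point of $\cU$. Therefore $I=[0,1]$, and Lemma \ref{lemma:invert} also gives nondegeneracy. \qed

\section{Fillings of pinched spheres}

Call a closed conformal manifold \emph{fillable} if it is the conformal infinity of a CCE manifold diffeomorphic to the ball with $\sup|W|\le B_n$. Weyl pinching is an open condition. By Theorem \ref{thm:exist}, fillability is locally constant on the set of Weyl pinched classes.

\subsection{Two families of examples}

\begin{corollary}\label{cor:convex}
A closed hypersurface of $\R^{n+1}$ with principal curvatures in $[1,\frac32]$ is fillable. For all sufficiently large $n$, the same holds with $[1,2]$.
\end{corollary}

\begin{proof}
Let $\mathrm{II}$ be the second fundamental form. The Gauss equation gives $R\ge n(n-1)$ and
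$$|W|\le\sqrt2\,\big|\mathrm{II}-\tfrac54h\big|^2\le\frac{\sqrt2\,n}{16}<\frac{n-1}9 .$$
So the hypersurface is Weyl pinched. If $\nu$ is the outer normal, the maps $x\mapsto(1-s)x+s\nu(x)$ deform it to the unit sphere, and the radii of curvature stay in $[\frac23,1]$. Now apply Theorem \ref{thm:exist}.

For the interval $[1,2]$ we get $|W|\le\sqrt2\,n/4$, and $\sqrt2/4<2-\sqrt2\le\liminf c_n$.
\end{proof}

\begin{remark}\label{rem:collapse}
The component of the round class contains classes of arbitrarily small Yamabe constant. Let $\psi$ be compactly supported in $(2,\infty)$, with $|\psi'|\le2$ and $|\psi''|\le1$. On $S^n\setminus S^1=\R^2\times S^{n-2}$ consider
$$h=(1+\epsilon\cosh^2r)^{-1}\big(dr^2+e^{-2\psi(r)}\sinh^2r\,d\vartheta^2+g_{S^{n-2}}\big).$$
Off the support of $\psi$ this equals $(\epsilon+\cosh^{-2}r)^{-1}g_{S^n}$. So $h$ extends smoothly to $S^n$, and in that region $W_h=0$ and $R_h\ge(n-1)(n-4)$.

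The Gauss curvature $\kappa$ of the first factor satisfies $|\kappa+1|=|\psi''+2\psi'\coth r-\psi'^2|<10$. For small $\epsilon$ it follows that $|W_h|\le20$ and $R_h\ge(n-2)(n-3)-22$ everywhere. Hence $[h]$ is Weyl pinched, and replacing $\psi$ by $s\psi$ joins it to the round class.

If $\psi'=2$ on a long interval starting near $r=2$, the circles become arbitrarily short on an annulus of unit width. Test functions supported on that annulus show that $Y(S^n,[h])$ is arbitrarily small.
\end{remark}

\subsection{An estimate for expanding solitons}
Let $(M,h)$ be as in Theorem \ref{thm:sphere}, and put $d=n+1$ and $\varepsilon=\frac1{60}$. We need a path from $h$ to the round metric along which the pinching deteriorates only by a factor independent of $n$.

We use a theorem of Deruelle \cite{D}. For a closed simply connected $(M,h)$ with $\cR_h\ge1$, there is a complete manifold $(E^d,g)$ with $\cR_g\ge0$ and a function $V$ satisfying
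$$\nabla^2V=Ric+\tfrac12g,$$
which is asymptotic to the cone over $(M,h)$. This means that, outside a compact set, $V=r^2/4+\mathrm{const}$, and the $j$-th derivative of $g-(dr^2+r^2h)$ is $O(r^{-2-j})$ for each $j\ge0$.

Let $\cL=\Delta+\nabla_{\nabla V}$. After adding a constant to $V$, the standard soliton identities read
\begin{equation}\label{eq:soliton}
\begin{gathered}
V=|\nabla V|^2+R+\tfrac d2,\qquad \cL V=V,\qquad \nabla R=-2Ric(\nabla V),\\
(\cL+1)Rm=-Q(Rm).
\end{gathered}
\end{equation}
Let $\mu$ and $\lambda$ be the largest eigenvalues of $Ric$ and $\cR$. Since the sectional curvature is nonnegative, $2\mu\le R$. We claim that, in the barrier sense,
\begin{equation}\label{eq:sub}
(\cL+1)w\ge-2\mu w\qquad\text{for }w=R,\ \mu,\ \lambda .
\end{equation}
For $R$ and $\mu$, take traces in the last equation of (\ref{eq:soliton}), and use $|Ric|^2\le\mu R$ and $\widehat{Rm}(Ric)\le\mu Ric$. For $\lambda$, recall that $Q(Rm)$ corresponds to the operator $2(\cR^2+\cR\#\cR)$. The product $\#$ preserves nonnegativity, so by \cite[Lemma 2.1]{BW}
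$$\cR^2+\cR\#\cR\le\lambda(\cR+\cR\#\mathrm{I})=\lambda\,Ric\wedge\mathrm{id}\le\lambda\mu .$$

\begin{proposition}\label{prop:soliton}
Let $\phi=d/(4V-d)\in(0,1]$. Then $\mu\le\varepsilon\phi$ and $\lambda\le\varepsilon\phi/d$ on $E$.
\end{proposition}

\begin{proof}
The conical asymptotics give, at infinity,
\begin{equation}\label{eq:limits}
\limsup\frac\mu\phi<\varepsilon,\qquad \limsup\frac R\phi<\varepsilon d,\qquad \limsup\frac\lambda\phi\le\frac\varepsilon d .
\end{equation}
For $V_1>0$ put $\omega=e^{V_1-V}(V_1/V)^{d/8}$. A function of $V$ satisfies $\cL(\zeta(V))=V\zeta'+|\nabla V|^2\zeta''$, and $|\nabla V|^2\le V-\frac d2$. A direct computation then gives
\begin{equation}\label{eq:super}
(\cL+1)\phi\le-\tfrac12\phi^2,\qquad (\cL+1)\omega\le-\tfrac d4\,\omega .
\end{equation}

We first observe that $(\mu-\varepsilon\phi)/\omega$ has no positive local maximum at a point where $R\le d/10$. At such a point we would have $\mu=\varepsilon\phi+b\omega$, with $0<b\omega\le d/20$. Then (\ref{eq:sub}) and (\ref{eq:super}) would give
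$$\tfrac\varepsilon2\phi^2+\tfrac d4b\omega\le2\mu^2\le4\varepsilon^2\phi^2+\tfrac d5b\omega,$$
which is false.

Next we prove that $R<d/10$ everywhere. Suppose not, and let $V_1$ be the maximum of $V$ on the compact set $\{R\ge d/10\}$. Since $V$ is strictly convex, $R\le d/10$ on $\Omega=\{V\ge V_1\}$, with equality at some point $z_1$ of $\{V=V_1\}$. The observation and (\ref{eq:limits}) give
$$\mu\le\varepsilon\phi+\tfrac d{20}\,\omega\quad\text{on }\Omega .$$
Let $b$ be the maximum of $(R-\varepsilon d\phi)/\omega$ on $\Omega$, attained at $z$. Evaluation at $z_1$ shows that $b\ge(\frac1{10}-\varepsilon)d=5\varepsilon d$.

If $z$ is an interior point of $\Omega$, then at $z$
$$\tfrac{\varepsilon d}2\phi^2+\tfrac d4b\omega\le2\mu R\le2\varepsilon d\phi\big(\varepsilon\phi+\tfrac d{20}\omega\big)+\tfrac d{10}b\omega .$$
This gives $b\le\frac23\varepsilon d$, a contradiction.

If $z\in\partial\Omega$, then $\nabla V(z)\ne0$, and we differentiate along $\nabla V/|\nabla V|^2$, which points into $\Omega$. By (\ref{eq:soliton}), the derivative of $R$ is at least $-2\mu\ge-R$. Hence
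$$-\varepsilon d\phi-b=-R\le-b\Big(1+\frac d{8V_1}\Big).$$
This gives $b\le8\varepsilon V_1\phi\le4\varepsilon d$, again a contradiction.

So $R<d/10$ on $E$. The observation now applies everywhere and gives $\mu\le\varepsilon\phi$. Finally, $(\cL+1+2\mu)\phi<0$, so $\lambda/\phi$ has no positive interior maximum. The bound for $\lambda$ follows from (\ref{eq:limits}).
\end{proof}

\subsection{Proof of Theorem \ref{thm:sphere}}
The function $V$ has a single critical point $o$; let $V_0=V(o)$. Along its gradient lines,
$$\frac{d|\nabla V|^2}{dV}=1+2Ric(\nu,\nu)\in[1,1+2\varepsilon],\qquad \nu=\frac{\nabla V}{|\nabla V|}.$$
Therefore $V-V_0\le|\nabla V|^2\le(1+2\varepsilon)(V-V_0)$.

For $\ell>V_0$, rescale $g$ by the factor $1/(4(\ell-V_0))$, and let $h_\ell$ be the metric induced on $\{V=\ell\}$. By the soliton equation and Proposition \ref{prop:soliton}, the principal curvatures of this level set lie in $[(1+2\varepsilon)^{-1/2},1+2\varepsilon]$. The rescaled ambient curvature operator along it lies between $0$ and $4(\ell-V_0)\varepsilon\phi/d\le\varepsilon$. The Gauss equation gives
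$$(1+2\varepsilon)^{-1}\le\cR_{h_\ell}\le(1+2\varepsilon)^2+\varepsilon .$$

The ratio of these bounds is less than $\frac87$. A metric with $1\le\cR\le\frac87$ has $R\ge n(n-1)$ and
$$|W|\le\tfrac1{14}\sqrt{2n(n-1)}<\frac{n-1}9 .$$
So $h$ and all the metrics $h_\ell$ are Weyl pinched. The gradient flow identifies the level sets and makes $h_\ell$ a smooth path.

As $\ell\to V_0$, the metrics $h_\ell$ converge smoothly, up to diffeomorphisms, to the ellipsoid
$$\{x\in T_oE:\ |x|^2+2Ric(x,x)=1\}.$$
The ratio of its extreme principal curvatures is at most $(1+2\varepsilon)^{3/2}<\frac32$. It is therefore Weyl pinched and fillable, by Corollary \ref{cor:convex}. As $\ell\to\infty$, the metrics $h_\ell$ converge in the same sense to $h$. Since fillability is locally constant on Weyl pinched classes, $(M,[h])$ is fillable. \qed

\end{document}
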